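# Galois covers of the projective line with prescribed fibres over a $p$-adic field

Claude

*Autonomous unpublished manuscript*

Let $k$ be a $p$-adic field and $G$ a finite group. Colliot-Thélène [3, Thm. 1] proved that every $G$-torsor over $k$ is a fibre of a geometrically connected $G$-cover of the projective line. His theorem holds over any large field of characteristic zero, and Moret-Bailly [17] removed the restriction on the characteristic (see also [13]). The appendix to [3] asks whether several fibres may be prescribed. It shows that this fails for $\mathbf Z/8$ over $\mathbf Q_2$, and leaves open the existence of further examples over $p$-adic fields.

Being two fibres of one torsor over an open set of the line generates an equivalence relation on $G$-torsors, called $R$-equivalence. Over a large field, $R$-equivalent torsors are fibres of a single torsor [18]. The problem is therefore to compute this relation. Over a $p$-adic field, Gille [8] proved that it is trivial when $p\nmid |G|$. For odd $p$, Moret-Bailly [19] treated the torsors split by the compositum of the maximal tame and the maximal abelian extensions. Abelian groups reduce to the theory of tori [4], and certain semidirect products are handled in [14]. In the present paper the problem is solved for all finite groups, with no restriction on the ramification.

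Embed $G$ in $\mathrm{GL}_n$, and let $X$ be a smooth compactification of $\mathrm{GL}_n/G$ over $k$. Each $G$-torsor $\mathcal E$ is the fibre at a $k$-point which is unique up to $\mathrm{GL}_n(k)$. So each $\alpha\in\mathrm{Br}(X)$ has a well-defined value $\alpha(\mathcal E)\in \mathrm{Br}(k)$.

Write $\Gamma_L$ for the absolute Galois group of a field $L$. Put $\mu=\mu_{p^\infty}$, and let $\mathrm{cyc}$ be the cyclotomic character. Let $g\in G$ have $p$-power order, and let $w\in G\times\Gamma_k$ satisfy $wgw^{-1}=g^{\mathrm{cyc}(w)}$. These elements define a homomorphism $\mathbf Z_p(1)\rtimes\widehat{\mathbf Z}\to G\times\Gamma_k$. A class $\alpha\in H^2(G\times\Gamma_k,\mu)$ pulls back to its *residue*
$$\langle\alpha;g,w\rangle\in H^2(\mathbf Z_p(1)\rtimes\widehat{\mathbf Z},\mu)=\mathbf Q_p/\mathbf Z_p ,$$
which is a continuous character in $w$ (compare [16]). We evaluate $\alpha$ on a torsor by restricting it to the graph of the corresponding homomorphism $\Gamma_k\to G$.

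**Theorem 1.** *Let $k$ be a $p$-adic field, $G$ a finite group, and $\mathcal E_1,\dots,\mathcal E_r$ $G$-torsors over $k$. The following are equivalent.*

*(i) There are an open set $U\subset\mathbf A^1_k$ and a geometrically connected $G$-torsor $V\to U$ such that each $\mathcal E_i$ is the fibre at a $k$-point of $U$.*

*(ii) The $\mathcal E_i$ are $R$-equivalent.*

*(iii) Every class of $p$-power order in $\mathrm{Br}(X)$ takes the same value on all the $\mathcal E_i$.*

*(iv) Every class in $H^2(G\times\Gamma_k,\mu)$ whose residues all vanish takes the same value on all the $\mathcal E_i$.*

**Theorem 2.** *Let $k$ be a $p$-adic field. Property (i) holds for all finite groups and all finite families of torsors if and only if $\mu_p\not\subset k$. If $\mu_p\subset k$, it fails for two torsors under a $p$-group.*

Thus over $\mathbf Q_p$, for $p$ odd, one may prescribe any number of fibres. The second assertion answers the last question of [3]. The Beckmann–Black problem over fields which are not large is not addressed here.

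We replace the coordinate of a $p$-adic disc by a tower of more and more ramified coordinates. The tower is modelled on the rings of Fargues and Fontaine [7], though none of their theory is used. In the limit the disc behaves like a curve over a finite field; Lemma 1, which expresses this, is close in spirit to [6] and [15]. Covers are then built one layer at a time, as in the Scholz–Reichardt method [22, Chap. 2]. Choosing each layer so that the later ones are unobstructed is an idea used over number fields by Harpaz and Wittenberg [11]. The obstruction in step (7) is a Chern–Simons invariant in the sense of [12]. The pieces are assembled by patching [9], [10].

## 1. Proof of Theorem 1

Let $\mathfrak o$, $\varpi$ and $\kappa$ be the ring of integers, a uniformizer and the residue field of $k$. In this section, Brauer groups are replaced by their $p$-primary parts. We write $L^*/p$ for $L^*/L^{*p}$, $\mathrm{Fr}$ for the Frattini subgroup, and $Z^*=\mathrm{Hom}(Z,\mu)$. If a profinite group $\mathcal G$ acts on $\mu$, we set
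$$h(\mathcal G)=\mathrm{Hom}\bigl(H^2(\mathcal G,\mu),\mathbf Q_p/\mathbf Z_p\bigr).$$
All homomorphisms respect the actions on $\mu$.

### (1) Reduction to two fibres

Clearly (i) implies (ii). A torsor over an open set of $\mathbf A^1_k$ is pulled back from $\mathrm{GL}_n/G$, and $\mathrm{Br}(\mathbf P^1_k)=\mathrm{Br}(k)$, so (ii) implies (iii).

A class $\alpha\in H^2(G\times\Gamma_k,\mu)$ defines a Brauer class on $\mathrm{GL}_n/G$. At a discrete valuation trivial on $k$, the values of its residue character are among the $\langle\alpha;g,w\rangle$. If these vanish, the class lies in $\mathrm{Br}(X)$. So (iii) implies (iv).

Assume (iv). It suffices to find, for each $i$, a cover of the line, connected or not, having $\mathcal E_1$ and $\mathcal E_i$ as fibres. Indeed, by [3, Thm. 1] there is a geometrically connected cover with fibre $\mathcal E_1$. Any cover is constant over a small disc about an unramified $k$-point. Choose disjoint smaller discs in such a disc. Into the $i$-th of them, glue the complement of a small disc about the $\mathcal E_1$-point of the $i$-th cover. By rigid GAGA the result is algebraic, and it is still geometrically connected.

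From now on we deal with two torsors, given by $\rho_1,\rho_2:\Gamma_k\to G$.

### (2) A tower of rings

Let $E$ be the fixed field of an automorphism of $\overline{\kappa((t_0))}$ over $\kappa((t_0))$ which induces the Frobenius on $\bar\kappa$. Then $E$ has residue field $\kappa$, and $\bar\kappa E$ is algebraically closed. Write $E$ as an increasing union of finite extensions $\kappa((t_n))$. Lift the inclusions to the rings $R_n=\mathfrak o[[t_n]]$, so that $t_n$ is a unit times a power of $t_{n+1}$. We call $n$ the *level*, and we raise it freely.

Let $\mathcal O_n$ be an $R_n$-algebra which is a henselian discrete valuation ring of mixed characteristic, with uniformizer $t_n$. Suppose its residue field $F$ is algebraic over $\kappa$, or separable algebraic over a global function field. We call the fraction field $H$ of $\mathcal O=\bigcup_m\mathcal O_n\otimes_{R_n}R_m$ *admissible*. It is henselian, with residue field $F$ and divisible value group.

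**Lemma 1.** *Let $H$ be admissible.*

*(a) Every finite extension of $H$ is admissible, and its residue degree equals its degree.*

*(b) The map $\mathrm{Br}(F)\to\mathrm{Br}(H)$ is an isomorphism.*

*Proof.* An extension whose residue degree equals its degree is defined at some level with ramification index one, so it is admissible. As the value group is divisible, we may assume $F$ separably closed. Then $\Gamma_H$ is a pro-$p$ group. We must show that a nontrivial extension $H(y^{1/p})$ has residue degree $p$, and that $\mathrm{Br}(H)=0$. We take $F$ imperfect; otherwise the same argument, without the terms in $b$, shows that every element is a $p$-th power.

Let $v(p)=1$, $\theta=p/(p-1)$ and $\lambda^{p-1}=-p$. Call $y$ *normal* if it is a unit with $\bar y\notin F^p$, or if $y=1+c^pg$ with $0<v(c^p)<\theta$ and $g$ a unit with $\bar g\notin F^p$. A normal element gives residue degree $p$.

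Fix a unit $b$ with $\bar b\notin F^p$. Up to a $p$-th power $y$ is a unit. For (a) we may assume $y\equiv1$ modulo the maximal ideal. The same holds modulo norms from $H(b^{1/p})$.

Give $H^\flat=\mathrm{Frac}(F\otimes_\kappa E)$ the Gauss valuation. A choice of coefficient field identifies $\mathcal O/\varpi$ with a quotient of the valuation ring of $H^\flat$. Hence any $x$ is congruent modulo $\varpi x$ to a sum $\sum_{j=0}^{p-1}c_j^pb^j$ with $v(c_j^p)\ge v(x)$. If $0<a=v(x)<\theta$, then
$$1-x\equiv(1-c_0)^p\prod_{j>0}(1-c_j^pb^j)$$
modulo elements of valuation at least $\min(2a,\ a+v(\varpi),\ 1+a/p)$. The right side is a norm from $H(b^{1/p})$. If it is not congruent to $(1-c_0)^p$, then $1-x$ is a normal element times a $p$-th power. Under iteration $a$ tends to $\theta$. So in both problems we may assume that $y=1+\lambda^pg$ with $v(g)>-\delta$, for $\delta>0$ as small as we like.

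In this range, $g\mapsto1+\lambda^pg$ is a homomorphism to $H^*/p$. It kills the maximal ideal and the elements $c^p-c$, and $g$ may be read in $H^\flat$.

(a) We may take $g\in V\otimes_{\bar\kappa}\bar\kappa E$, where $V=H^0(D)$ for an effective divisor $D$ on a curve whose function field has separable closure $F$. Choose a complement $V_1$ to $V\cap F^p$, adapted to the filtration by the spaces $H^0(\lfloor D/p^j\rfloor)$. Replacing terms $c^p$ by $c$ repeatedly, we reduce $g$ to an element of $V_1\otimes\bar\kappa E$ plus a constant. The constant has the form $c^p-c$. If the other term is integral, $y$ is a $p$-th power. Otherwise $y$ is normal.

(b) By Tsen's theorem, the equation $c_0^p-c_0+\sum_{j>0}c_j^pb^j=g$ has a solution in $H^\flat$: its homogenization has $p+1$ variables and no zero at infinity. Since $v(\sum_{j\ge 0} c_j^pb^j)=\min v(c_j^p)$, we have $v(c_j^p)>-\delta$ for all $j$. So $y$ is a norm, and the symbol $(y,b)$ vanishes. The possible elements $b$ generate $H^*/p$. By the Merkurjev–Suslin theorem, $\mathrm{Br}(H)=0$. ∎

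When $\mu_p\subset H$ and $F$ is a henselian local field, we shall use the standard formulas ([2, §4], [21, XIV §5])
$$\mathrm{inv}(y,1+\lambda^pf)=\pm\tfrac1p\mathrm{Tr\,Res}(\bar f\,d\log\bar y),\qquad 
\mathrm{inv}(1+cg,1+\lambda^pc^{-1}f)=\pm\tfrac1p\mathrm{Tr\,Res}(\bar f\,d\bar g).\tag{2.1}$$
Here $y$ is a unit, $f$ and $g$ are integral, and $c$ is a $p$-th power with $0<v(c)<\theta$.

### (3) Discs, nodes and flux

Blow up the closed point of $\mathrm{Spec}\,R_0$, and then the point where the exceptional curve meets the strict transform of $\varpi=0$. We get two curves $C_-$ and $C_+$. They cross at the *initial node*, with equation $ss'=t_0$, where $s=\varpi/t_0$.

A *model* is obtained from this surface by finitely many of the following operations, the blow-ups taking place over the initial node:

- base change to $R_m$;
- blowing up a smooth closed point of the exceptional locus;
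- *subdividing* a node $ss'=t_m^a$, by blowing up $(s,t_m^b)$ with $0<b<a$.

The exceptional curves, or *components*, are projective lines over finite fields. They form a tree.

For a component $C$, let $H=H_C$ be the limit over all levels of the henselized fields at its generic point. It is admissible, and its residue field $F$ is the function field of $C$. For a closed point $x\in C$, let $A_x$ be the limit of the henselian local rings. It lies in the *branch field* $H_x$, the unramified extension of $H$ whose residue field is the henselization $F_x$.

A smooth point is called a *disc*. A *coordinate* on it is an element $s$ such that $(s,t_m)$ is the maximal ideal at some level. Put $B_x=A_x[1/t_0]$.

A disc may be *marked* by a coordinate $s$. In that case we put $B_x=A_x[1/t_0s]$, and its *inner end* is the henselized field $K_x$ at the prime $s$. By Lemma 1(a), the residue field of $K_x$ has Galois group $\widehat{\mathbf Z}$, generated by a Frobenius.

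In all cases put $\pi_x=\pi_1(B_x)$. The *ends* of $x$ are its branch fields and its inner end. So an unmarked disc has one end, and a node or a marked disc has two.

Each end has an invariant $\mathrm{inv}:\mathrm{Br}\simeq\mathbf Q_p/\mathbf Z_p$. For $K_x$ we take minus the residue evaluated at the Frobenius. By Lemma 1, the $p$-extensions of a branch field form a class formation [21, XI]. In particular the symbol is nondegenerate, and local norms are the kernel of the reciprocity map. By the same lemma, $\mathrm{Br}(H)$ satisfies the Hasse principle and the reciprocity law of the global field $F$.

Call an extension of $H$ *tame* if it is unramified, with tamely ramified residue extension. It extends over $A_x$ (marked if necessary) by adjoining roots of unity and a root of order prime to $p$ of a unit times $s$. The resulting *tame cover* again consists of discs or nodes. Any finite extension of $H$ extends to an étale cover of $B_x$ for almost all discs $x$.

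**Lemma 2.** *(a) We have $\mathrm{Pic}(B_x)=0$. For an unmarked disc, $\mathrm{Br}(B_x)=0$. Otherwise $\mathrm{Br}(B_x)$ consists of the symbols $(\psi,s)$, with $\psi$ a character of the finite residue field. It injects into each end, and the invariants at the two ends are opposite.*

*(b) Blow up or subdivide $x$ closer and closer to $C$. The resulting "thin" nodes on $C$ all have branch field $H_x$. The union of their rings $A$ is the rank two valuation ring of $H_x$, and the union of their rings $B$ is $H_x$. In particular, any finite cover of $H_x$ extends over a thin node.*

*(c) If $x$ is a disc, a connected Galois cover of $B_x$ which is a $p$-extension of a tame cover remains connected over $H_x$.*

*Proof.* (a) By Lemma 1(b), a Brauer class is unramified along the branches at a high level. For an unmarked disc it therefore extends to the regular henselian ring by purity, and vanishes. For a marked disc, first subtract a symbol $(\psi,s)$. In both cases $\mathrm{Pic}=0$ by regularity.

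For a node $ss'=t_m^a$, consider the regular $\mathbf Z/a$-graded ring
$$\tilde A=A[u,u']/(u^a-s,\ u'^a-s',\ uu'-t_m).$$
It is a $\mu_a$-torsor over the punctured spectrum of $A$. A line bundle on the latter gives a graded free $\tilde A$-module of rank one, so it is trivial on $B$.

An Azumaya algebra on the punctured spectrum gives, by reflexive extension, a graded Azumaya algebra over $\tilde A$. Over $\bar\kappa$, a homomorphism $\mu_a\to\mathrm{PGL}_r$ lifts to $\mathrm{GL}_r$. So after an extension of the residue field, the closed fibre has an idempotent of rank one and degree zero. This idempotent lifts by Hensel's lemma and splits the algebra.

Thus each class has the form $(\psi,f)$, where $f\in B^*$ is a unit of $A$ times $t_m^is^j$. In the limit, units and $t_m$ contribute nothing. Finally $s=t_m^a/s'$, which gives the opposite signs.

(b) Up to a monomial, a nonzero element of $A_x$ is $s^d$ times a unit, plus an element of the ideal of the branch. On a thin enough node that ideal lies in $(s^{d+1})$, so the element is a monomial times a unit. Hence the union of the rings $A$ is a valuation ring, and it is the henselization at the rank two valuation.

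(c) By the Frattini argument it suffices to treat a Kummer class of $B_x$ which is trivial on the branch. Its order along $s$ is divisible by $p$. So it extends over $A_x$ by purity, and it is trivial. ∎

The *flux* of a homomorphism $\rho$ from the Galois group of an end to $\mathcal G$ is the element $\alpha\mapsto\mathrm{inv}(\rho^*\alpha)$ of $h(\mathcal G)$. We refer to the following facts as *reciprocity*.

- If $\rho$ is defined on $\pi_x$, its fluxes at the ends of $x$ add up to zero.
- If $\rho$ is defined on $\Gamma_H$, its fluxes at the points of $C$ are almost all zero and add up to zero.

### (4) Patching

Suppose $G$-torsors are given on the branch fields of a point $x$. To *fill* $x$ is to give a modification of the model over $x$, together with $G$-torsors over the fields $H_C$ of the new components and over the fields $\mathrm{Frac}\,A_y$ of the points $y$ above $x$. These must agree with each other, and with the given torsors, on all branch fields. Finitely many fillings may be combined. As the components form a tree, compatible torsors may be described by homomorphisms which agree exactly.

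It is enough to fill the initial node, with $\mathcal E_1$ on the branch of $C_-$ and $\mathcal E_2$ on that of $C_+$.

Indeed, put these constant torsors on the rest of $C_-$ and $C_+$. The torsor on each component spreads to a formal neighbourhood of an open subset. Only finitely many points remain, so all the data are defined at one level $m$. The model is a blow-up of $\mathrm{Spec}\,\mathfrak o[[t_m]]$ supported at the closed point. So it comes from a normal model of the projective line over $k$ with coordinate $t_m$. Put $\mathcal E_2$ on the remaining component of that model.

Compatible $G$-torsors over the patches of such a model come from a $G$-torsor over the function field ([9, Thms. 6.4, 7.1], [10, Thm. 2.3 and §3]). We obtain a torsor over $k(t_m)$, with fibre $\mathcal E_1$ at $0$ and $\mathcal E_2$ at $\infty$.

### (5) Approximation

Let $L/H$ be a finite tame extension containing $\mu_p$, and let $M/L$ be a finite Galois $p$-extension with group $D$. For a place $y$ of the residue field of $L$, we have a ring $A_y$, a branch field $L_y$ and a reciprocity map $\mathrm{rec}_y:L_y^*\to D^{\rm ab}$.

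Choose subgroups $U_y\subset L_y^*/p$. Each must contain $1+s^NA_y$ for some $N$, and almost all must equal the image of $A_y^*$. For example, if $y$ has two ends, we may take the units of $A_y$ which are $p$-th powers at the other end. By Lemma 2(b), we may also require orthogonality to finitely many given characters at finitely many places.

**Lemma 3.** *Let $z_y\in L_y^*/p$ be almost all trivial, with $\sum\mathrm{rec}_y(z_y)=0$ in $D^{\rm ab}/p$. There are $z\in L^*/p$ and a finite set $Y$ of places, avoiding any given finite set, such that:*

- *$z/z_y$ is a local norm from $M$ for all $y$;*
- *$z/z_y\in U_y$ for $y\notin Y$;*
- *for $y\in Y$, we have $z=\xi^{\pm1}$ for a coordinate $\xi$ whose prime splits completely in $M$.*

*The places of $Y$ have degree one over distinct points of $C$.*

*Proof.* The decomposition groups generate $D$, by Chebotarev's theorem for the residue fields. After multiplying the $z_y$ by $p$-th powers, we may therefore assume that the sum vanishes in $D^{\rm ab}$.

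We first find $z^0$ such that all the $z^0/z_y$ are local norms, by induction on $|D|$. Let $\chi$ cut out a subextension $L'/L$ of degree $p$, with generator $\gamma$. The invariants of the symbols $(\chi,z_y)$ define a class in $\mathrm{Br}(L)$. It is split by $L'$, so it equals $(\chi,z')$ for some $z'$.

Each $z_y/z'$ is then the norm of elements $z'_{y'}$ at the places of $L'$ above $y$. For almost all $y$ it is already a norm from $M$, by Lemma 2(a), and we discard these places. The sum of the $\mathrm{rec}(z'_{y'})$ lies in $(\gamma-1)\mathrm{Gal}(M/L')^{\rm ab}$. We make it zero by multiplying by a finitely supported family of the form $w^{\gamma-1}$, and apply induction.

Now write $z^0/z_y=N(w_y)$ at the finitely many places where $z_y\ne1$, or $z^0\notin U_y$, or $U_y$ is exceptional. Put $w_y=1$ elsewhere. We may take the $w_y$ of valuation zero. Work at a level $n$, modulo a power $t_n^e$ such that units congruent to $1$ are $p$-th powers.

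At almost all places the normalization of the model in $M$ is a disc. Form the restricted product $J$ of the groups of units modulo $t_n^e$ of the branch fields of $M$, relative to these discs. The norm is continuous, so an open subgroup $J_0=\prod J_{y'}$ has its norm in $\prod U_y$.

We claim that, modulo $J_0$ and global elements, $(w_y)$ is a product of factors $\xi^{\pm1}$, where the $\xi$ are coordinates at distinct new places of degree one over $C$. Modulo $t_n$ this is Dirichlet's theorem, since such places have density one. We may use as many places as we like. To pass from $t_n^i$ to $t_n^{i+1}$, replace each $\xi$ by $\xi+t_n^ia$. This allows a simple pole at each of the chosen places. The obstruction lies in $H^1$ of a fixed line bundle twisted by these places, and it vanishes if there are enough of them.

Let $w\in M$ be the global element so obtained. Then $z=z^0/N(w)$ has the required properties. ∎

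**Lemma 4.** *Let $M/H$ be a finite Galois extension containing $\mu_p$, and let $w$ be an element of $p$-power order in its group. Infinitely many discs of $C$ have a coordinate at whose prime the Frobenius generates a conjugate of $\langle w\rangle$.*

*Proof.* Work at the places of $M^w$ of degree one over $C$; the norm of a coordinate at such a place is a coordinate. If $w=1$, any coordinate will do. Otherwise we need a prime which is inert in the subextension $M^w(y^{1/p})$ of degree $p$.

If that extension is unramified, apply Chebotarev's theorem. If not, it has ramification index one at some level by Lemma 1. Making $y-1$ as small as possible, we may take $y$ normal. At almost every place, $y$ is then a $p$-th power times $1+c^p\xi_0$, with $\xi_0$ a coordinate and $0\le v(c^p)<\theta$. Take $\xi=\xi_0-\lambda^pc^{-p}u$, where $u$ is a unit whose residue has nonzero trace to $\mathbf F_p$. ∎

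### (6) The group $\Gamma$

Let $\Gamma=\mathrm{Gal}(k'(\mu)/k)$ for a large finite Galois extension $k'/k$. Its wild inertia subgroup $W$ is open. We require that $\rho_1$ and $\rho_2$ factor through $\Gamma$, and that:

(6.1) *If $\Delta$ is a subgroup of $\mathrm{cyc}(\Gamma)$ containing $\mathrm{cyc}(W)$, then $H^3(\Delta,\mu)$ dies on the preimage of $\Delta$ in $\Gamma$.*

This is possible because there are finitely many such $\Delta$, each $H^3(\Delta,\mu)$ is finite, and $\mathrm{cd}_p\Gamma_k=2$.

The groups below contain an open central subgroup acting nontrivially on $\mu$, so their groups $H^i(-,\mu)$ are finite. A homomorphism to a subgroup or subquotient of $G\times\Gamma$ is always understood to induce the natural homomorphism to $\Gamma$.

### (7) Filling a disc

**Proposition 1.** *Let $x$ be a disc and $\rho:\Gamma_{H_x}\to G\times\Gamma$ a homomorphism. Suppose that its image is a pro-$p$ group, that the projection of this image to $\Gamma$ contains $W$, and that $\rho$ has flux zero in $h(\mathrm{im}\,\rho)$. Then the $G$-torsor defined by $\rho$ can be filled.*

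*Proof.* Let $\mathcal G$ be the image of $\rho$ in $G\times\mathbf Z_p^*$ under $(1,\mathrm{cyc})$, and let $P=\mathcal G\cap G$. We have $\mu_p\subset A_x$, and we identify $\mu_p$ with $\mathbf F_p$.

In this proof we replace all fundamental groups by their maximal pro-$p$ quotients. By Lemmas 1 and 2, those of components, nodes and discs become free over the constant $\mathbf Z_p$-extension. So they have cohomological dimension at most $2$.

Choose a chain of normal subgroups of $\mathcal G$ from $P$ to $1$, with quotients of order $p$, passing through $P\cap\mathrm{Fr}(\mathcal G)$. For a member $N$, put $\bar{\mathcal G}=\mathcal G/N$. A *partial filling* consists of the following.

(7.a) A chain of components, obtained by blowing up $x$ and subdividing, with finitely many marked discs.

(7.b) Compatible homomorphisms $\bar\rho$ to $\bar{\mathcal G}$ on all these components, nodes and discs, agreeing with $\rho$ on the outer end $H_x$. On each node, every nonzero element of $H^1(\bar{\mathcal G},\mathbf F_p)$ must pair nontrivially with a unit of $B$. In particular $\bar\rho$ is onto on each component.

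(7.c) At the inner end of each marked disc, a lift of $\bar\rho$ to $\mathcal G$ with flux zero, again denoted $\rho$.

By reciprocity, all fluxes of $\bar\rho$ vanish. For $N=1$ we get a filling.

*The invariant.* A class in the finite relative group $H^3(\bar{\mathcal G},\mathcal G;\mu)$ is given by a $3$-cocycle $c$ on $\bar{\mathcal G}$ and a cochain $b$ on $\mathcal G$ with $db=c$. On each component $C$ and each point $y$, choose a cochain $a_C$ or $a_y$ with coboundary $\bar\rho^*c$. Put
$$\mathrm{cs}(c,b)=\sum_{y\in C}\mathrm{inv}(a_y-a_C)+\sum\mathrm{inv}(a_y-\rho^*b).$$
The first sum runs over the branches of the new components. The second runs over the outer end and the inner ends. Almost all terms vanish, since $a_C$ extends over almost all discs. By reciprocity, the result depends neither on the choices nor on the representative, and it is unchanged by subdivision.

We construct partial fillings with $\mathrm{cs}=0$ by descending induction on $N$.

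For $N=P$, take one component. Make its node so thin that $\rho$ extends over it and every nonzero character of $\mathcal G$ pairs nontrivially with a unit. Let $\bar\rho$ be the cyclotomic character, which takes values in $\bar{\mathcal G}$ by Lemma 2(c). By (6.1), one cochain $a$ coming from $\Gamma$ serves everywhere. Then $\mathrm{cs}(c,b)$ is the flux of $\rho$ evaluated on $a-b$, which is zero.

Let $N'$ be the next member of the chain. Put $\mathcal G'=\mathcal G/N'$ and $Z=N/N'$, and let $g\in N$ generate $Z$. Let $e_0$ be a cocycle for the central extension $\mathcal G'\to\bar{\mathcal G}$. Let $f:\mathcal G'\to Z$ be a cochain with $df=e_0$ and $f(z\gamma)=z+f(\gamma)$.

We use finitely many normalized cochains, representing the relevant cohomology classes. Choose an open subgroup $\Omega\subset\mathcal G\cap(1\times\mathbf Z_p^*)$ so small that they factor modulo $\Omega$. We also ask that $\Omega$ act trivially on the $|P|$-th roots of their values.

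Any homomorphism from an inner end to $Z\times\Omega$ then lifts to $\langle g\rangle\times\Omega$. Such a lift has flux zero, because a cyclic group has trivial Schur multiplier. We always use such lifts at newly marked discs. For the same reason, these discs contribute nothing to $\mathrm{cs}$ on classes coming from $\bar{\mathcal G}$.

*First step: lifting to $\mathcal G'$.* Since all fluxes vanish, Lemmas 1 and 2 give lifts $\rho_C$ and $\rho_y$ to $\mathcal G'$ on every piece. We take $\rho_y$ to be the extension of $\rho_C$ for almost all $y$. On marked discs we make the lift agree with $\rho$ at the inner end; this is possible since $B_y^*\to K_y^*/p$ is onto. We also make it agree with $\rho$ at the outer end, as follows.

- If $Z\not\subset\mathrm{Fr}(\mathcal G')$, then $\mathcal G'=\bar{\mathcal G}\times Z$, and there is still only one node. We use on it the new character of $\rho$.
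- Otherwise we subdivide the outer node so that $\rho$ extends over its outermost part.

Let $z_y$ be the difference of $\rho_y$ and $\rho_C$ on the branch, and put $o_C=\sum_{y\in C}\mathrm{rec}_y(z_y)\in\bar{\mathcal G}^{\rm ab}/p$. For a character $\chi$ of $\bar{\mathcal G}$, evaluate $\mathrm{cs}$ on $(\chi\cup e_0,-\chi\cup f)$, using the cochains given by these lifts. We find $\chi(\sum_Co_C)=0$.

Twisting the lift on an inner node by a unit changes the two adjacent $o_C$ by opposite amounts. By (7.b) this amount is arbitrary. So we may make every $o_C$ zero.

On each component apply Lemma 3, with $M$ cut out by $\bar{\mathcal G}/\Omega$. At nodes and marked discs, let $U_y$ consist of units trivial at the other end. Twist $\rho_C$ by $z$, twist each $\rho_y$ by $z/z_y$, and mark the discs of $Y$. A unit which is trivial at one end of a node does not affect pairings, so (7.b) persists.

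We obtain a partial filling $\rho'$ for $\mathcal G'$. Its invariant vanishes on all $(c,b)$ with $c$ inflated from $\bar{\mathcal G}$.

*Second step: the classes with $c|_Z=0$.* We have $H^1(Z,\mu)=\mathbf F_p$ and $H^2(Z,\mu)=0$. By the Hochschild–Serre spectral sequence, such a class has a representative
$$c=e\cup f+c_1,$$
where $e$ is an $\mathbf F_p$-valued $2$-cocycle on $\bar{\mathcal G}$ and $c_1$ is a cochain on $\bar{\mathcal G}$. The class of $e$ vanishes exactly when $c$ is inflated. So on this subgroup $\mathrm{cs}$ is a linear function of $e$. Extend it to a linear form $w$ on $H^2(\bar{\mathcal G},\mathbf F_p)$.

As all fluxes vanish, we may write $\bar\rho^*e=dr$ on every piece, linearly in $e$. On the innermost component $C$, the cochains $r_C$ define a homomorphism to a central extension of $\bar{\mathcal G}/\Omega$ with kernel $H^2(\bar{\mathcal G},\mathbf F_p)^\vee$. This is a Frattini extension, so the homomorphism is onto. Let $M$ be the field it cuts out.

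By Lemma 4, some new prime has Frobenius a nonzero multiple of $w$ (if $w=0$ there is nothing to do). Since $w$ lies in the Frattini subgroup, Lemma 3 gives a class $z$ with any prescribed order at that prime, whose other new primes split in $M$. We take $z$ trivial at the other ends of the node and of the old marked discs. We also take it orthogonal to the characters $r_y-r_C$ on all branches.

Twist $\rho'$ by $z$, and mark the new primes. The pull-back of $c$ changes by $e\cup z=d(r\cup z)$, so we may add $r\cup z$ to each cochain $a$. The old terms of $\mathrm{cs}$ are unchanged. A new prime contributes $\pm\,\mathrm{ord}(z)\,r(\mathrm{Frob})$. With the right order at the first prime, $\mathrm{cs}$ now vanishes on all classes with $c|_Z=0$.

*Third step: the remaining classes.* The classes just treated form a subgroup of index at most $p$, since $H^3(Z,\mu)\simeq\mathbf Z/p$. Suppose the index is $p$. Then $g^p\neq1$.

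By Lemma 4, choose a new prime whose Frobenius generates $Z$ modulo $\Omega$. Mark it without changing $\rho'$, and choose the lift to $\langle g\rangle\times\Omega$ which sends a generator of inertia to $g^p$.

The new term of $\mathrm{cs}$ depends only on the restriction of $(c,b)$ to $H^3(Z,\langle g\rangle;\mu)$, a group which injects into $H^3(Z,\mu)$. It is generated by a pair $(\chi\cup e_1,-\chi\cup f_1)$, where $\chi$ is a character of $Z$ and the cochain $f_1$ restricts to a nonzero character of $\langle g^p\rangle$. On this pair the new term is $\pm\chi(\mathrm{Frob})f_1(g^p)\ne0$.

After at most $p-1$ such markings, $\mathrm{cs}=0$. This completes the induction. ∎

### (8) Lifting along a component

Let $\mathcal G$ be the quotient of an open subgroup of $G\times\Gamma$ by a subgroup of $G$. Let $Z$ be a minimal normal $p$-subgroup of $\mathcal G$ in the image of $G$, and put $\bar{\mathcal G}=\mathcal G/Z$. Let $\bar\rho:\Gamma_H\to\bar{\mathcal G}$ be surjective. Assume:

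(8.a) The image $\bar{\mathcal I}$ of the inertia group is open.

(8.b) The group $\bar{\mathcal G}$ has an open normal pro-$p$ subgroup whose fixed field $L_0$ is tame. Homomorphisms on the groups $\pi_x$ are required to induce the corresponding tame covers.

(8.c) The action on $Z$ factors through a group having a normal cyclic subgroup of order prime to $p$, with cyclic quotient.

Pass to the quotient of the group in (8.c) which acts faithfully. A Sylow $p$-subgroup then acts faithfully on the normal cyclic subgroup, and so permutes its faithful characters freely. Only these characters occur in $Z$, so $Z$ is free over the Sylow subgroup. Hence $Z$ is a direct summand of a module induced from copies of $\mu_p$ over a field $L\subset L_0$, with $L_0/L$ a $p$-extension.

By Shapiro's lemma, the preceding results for $\mu_p$ apply to $Z$:

- $H^2(H,Z)$ satisfies the Hasse principle, and $H^2(H_x,Z)$ is dual to $H^0(H_x,Z^*)$;
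- $H^2(\pi_x,Z)$ injects into each end, and vanishes for an unmarked disc;
- $H^1(\pi_x,Z)\to H^1(K_x,Z)$ is onto for a marked disc;
- Lemma 3 holds for classes in $H^1(-,Z)$.

Let $\bar{\mathcal G}_x$ be the decomposition group at $x$. Let $\mathcal G_x$ and $\mathcal I$ be the preimages of $\bar{\mathcal G}_x$ and $\bar{\mathcal I}$ in $\mathcal G$.

Divide the points of $C$ into *free* and *fixed* ones. Almost all points with $\bar{\mathcal G}_x$ pro-$p$ must be free, and almost all fixed points must be unmarked discs. At each fixed point, suppose that $\bar\rho$ extends to $\pi_x$ and that a lift $\rho_x:\pi_x\to\mathcal G_x$ is given.

**Lemma 5.** *Let $\Phi_x\in h(\mathcal G_x)$ be lifts of the fluxes of $\bar\rho$, almost all zero, with sum zero in $h(\mathcal G)$. At fixed points let $\Phi_x$ be the flux of $\rho_x$. Suppose that $\mathcal G_{x_1}$ has index prime to $p$ for some free point $x_1$. Then $\bar\rho$ has a lift $\rho$ such that:*

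- *its fluxes are the $\Phi_x$;*
- *it maps inertia onto $\mathcal I$;*
- *at each fixed point it extends to $\pi_x$, and agrees with $\rho_x$ at the other end if there is one.*

*Proof.* We first describe the effect of twisting. There is a $\mathcal G$-equivariant central extension of $Z$ by $\Lambda^2Z$ whose commutator is the natural pairing. For odd $p$, use the cocycle $\frac12z\wedge z'$. For $p=2$, write $Z$ as a summand of a permutation module, and lift the basis of the latter to involutions. This extension gives a class $q\in H^2(Z\rtimes\mathcal G,\Lambda^2Z)$, trivial on $\mathcal G$.

For $\alpha\in H^2(\mathcal G_x,\mu)$, let $\alpha_Z\in\mathrm{Hom}(\Lambda^2Z,\mu)$ be its restriction to $Z$. Pull $\alpha$ back by the multiplication $Z\rtimes\mathcal G_x\to\mathcal G_x$. The spectral sequence of this split extension gives a unique class $\partial\alpha\in H^1(\mathcal G_x,Z^*)$ such that, for any homomorphism $\rho$ and cocycle $z$,
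$$(z\rho)^*\alpha=\rho^*\alpha+z\cup\rho^*\partial\alpha+\alpha_Z(q(z)).\tag{8.1}$$
The restriction of $\partial\alpha$ to $Z$ is $\pm\alpha_Z$. If $\alpha_Z=0$, then $\partial\alpha$ comes from $\bar{\mathcal G}_x$, and it vanishes exactly when $\alpha$ is inflated. The map $\partial$ commutes with restriction and corestriction.

We shall use the following remark twice. Let $D$ be a map between cohomological functors of the subgroups of $\mathcal G$, commuting with restriction and corestriction. Suppose that linear forms $d_x=c_x\circ D$ have sum zero on $\mathcal G$. Then $c=\sum c_x$ vanishes on the image of $D$. Subtracting $c\circ\mathrm{cores}/[\mathcal G:\mathcal G_{x_1}]$ from $c_{x_1}$, we may arrange that $\sum c_x=0$.

The local obstruction to lifting $\bar\rho$ is computed by its flux, on classes which die in $\mathcal G_x$. It vanishes since $\Phi_x$ exists. So there is a global lift $\rho_0$. At almost all fixed discs we may take $\rho_x$ to be its extension.

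*The linear correction.* Let $d_x$ be $\Phi_x$ minus the flux of $\rho_0$. It vanishes on inflated classes. On the classes with $\alpha_Z=0$ we can therefore write $d_x=c_x\circ\partial$, with $c_x$ a linear form on $H^1(\bar{\mathcal G}_x,Z^*)$.

At fixed points, let $z_x$ be the difference of $\rho_x$ and $\rho_0$, and take for $c_x$ the pairing with $z_x$. By the remark, we may assume $\sum c_x=0$. At free points, choose $z_x\in H^1(H_x,Z)$ representing $c_x$.

Let $L_1/H$ be the unramified extension with group $\bar{\mathcal G}/\bar{\mathcal I}$, and let $F_1$ be its residue field. Choose a free disc $x_0$ which splits in $L_1$ and over which $\rho_0$ extends. There the characters of $\bar{\mathcal I}$ are ramified, hence independent of the constant character. So we may choose $z_{x_0}$ so that, in addition, its residue class in $F_{x_0}^*/p\otimes Z(-1)$ has nonzero order.

Apply Lemma 3, with $M$ so large that the characters of order $p$ of all the decomposition groups over $L$ factor through it. At fixed points with two ends, use units trivial at the other end. The points below $Y$ have pro-$p$ decomposition group, so they may be taken free. The twist $\rho=z\rho_0$ satisfies the conditions at fixed points. By (8.1), it has the right fluxes on all classes with $\alpha_Z=0$.

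If $Z\subset\mathrm{Fr}(\mathcal I)$, we are done. Indeed inertia maps onto $\mathcal I$, and each $\partial\alpha$ vanishes on $Z$, so $\alpha_Z=0$ for all $\alpha$.

Otherwise $Z\cap\mathrm{Fr}(\mathcal I)=1$. Let $\chi\in H^1(\mathcal I,\mu_p)$ be nonzero on $Z$. Since $Z$ is simple, the residue class of $\rho^*\chi$ in $F_1^*/p$ has nonzero order at some place above $x_0$. This has two consequences. First, inertia maps onto $\mathcal I$. Second, restriction to $Z$ factors through the image $V$ of $H^1(\mathcal I,\mu_p)$ in $F_1^*/p$.

*The quadratic correction.* The remaining errors vanish at fixed points, and have the form $\alpha\mapsto c_x(\alpha_Z)$, with $c_x$ a linear form on $\mathrm{Hom}(Z,Z^*)^{\mathcal G_x}$. By the remark, we may assume $\sum c_x=0$. Lift the $c_x$ to linear forms $c_y$ on $\mathrm{Hom}(Z,Z^*)$, indexed by the places of $F_1$ above free points. Adjusting them above one free point, we get $\sum c_y=0$.

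There is an Artin–Schreier class $\varepsilon\in H^1(F_1,Z)$ such that
$$\mathrm{inv}_y(\varepsilon\cup\rho^*\chi)=c_y(\chi|_Z)\qquad(\chi\in H^1(\mathcal I,Z^*))$$
at these places. Above fixed points we may take it unramified, and trivial at any finite number of them. Indeed, by (2.1) these are conditions on residues against $d\log V$. By duality for the adeles of $F_1$, the obstructions are the global differentials which lie in $d\log V$ at each free place. These lie in $d\log V$, and they give exactly the condition $\sum c_y=0$.

Twist $\rho$ by the corestriction of $\pm\varepsilon$. The term $q$ in (8.1) vanishes, because $\mathrm{cd}_pF=1$. The fluxes become the $\Phi_x$, and the other properties are preserved. ∎

### (9) Filling components and nodes

**Proposition 2.** *Let $\mathcal G\subset G\times\Gamma$ be open, let $P\subset G$ be a normal $p$-subgroup of $\mathcal G$, and let $\delta:\Gamma_H\to\mathcal G/P$ be surjective. Assume that:*

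- *inertia maps onto $W$ in $\Gamma$, (8.b) holds for $\delta$, and (8.c) holds for the chief factors in $P$;*
- *$\delta$ extends over all discs of $C$, finitely many of which are marked and carry a lift to $\mathcal G$ at the inner end;*
- *the decomposition group at some node has index prime to $p$.*

*At the nodes, let $\Phi_x\in h(\mathcal G_x)$ be lifts of the fluxes of $\delta$, where $\mathcal G_x$ is the preimage of the decomposition group. Suppose their sum in $h(\mathcal G)$ equals the sum of the fluxes at the inner ends. Then $\delta$ has a lift with these fluxes, whose inertia contains $P$, and for which all discs of $C$ can be filled.*

*Proof.* Apply Lemma 5 to the successive chief factors. The fixed points are the marked discs and the discs whose decomposition group is not pro-$p$. At each stage they carry a local lift, agreeing with the given one at an inner end. Ask for flux zero at the free discs. At the end, almost all of these extend without modification, and Proposition 1 fills the others. ∎

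Now let $\mathcal G\subset G\times\Gamma$ be such that $\mathcal G\cap G$ is a $p$-group and the projection $\Gamma'$ of $\mathcal G$ contains $W$. Let $\mathcal P$ be the preimage of $W$. The following definitions also apply to the quotients of $\mathcal G$ by normal subgroups of $\mathcal G\cap G$.

A surjection from a branch to $\mathcal G$ is *full* if its image still contains $\mathcal P$ after extension of the constants to $\bar\kappa$. A surjection from a node is *full* if every nonzero element of $H^1(\mathcal P,\mathbf F_p)$ pairs nontrivially with a unit of the ring $A$ of the tame cover with group $\Gamma'/W$.

(9.a) Fullness on a node passes to its subdivisions. On each subdividing component, inertia maps onto $\mathcal P$. Indeed the units of $A$ have constant residue there, so they pair trivially with unramified characters.

(9.b) A full homomorphism on a branch extends to a full homomorphism on a thin node. Indeed each character is independent of the constant one, so it pairs nontrivially with a unit of the rank two valuation ring. Now use Lemma 2(b).

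(9.c) On the initial node, the natural homomorphism is onto $\Gamma$ and is full. Indeed $\varpi=st_0$, so for each finite tame extension of $k$ the Brauer group injects into the ends. Apply local class field theory.

**Proposition 3.** *Let $x$ be a node on which the natural homomorphism to $\Gamma'$ is full. Two full homomorphisms to $\mathcal G$ on the ends of $x$, with opposite fluxes $\pm\Phi$, can be joined by a filling.*

*Proof.* We lift through the chief factors $Z$ of $\mathcal G\cap G$, and write $\mathcal G\to\bar{\mathcal G}$ for the current step. At each stage we have a subdivision and compatible homomorphisms with these properties:

- they agree with the given ones at the two ends;
- on the nodes they are full, with flux $\pm\Phi$;
- on the components, inertia maps onto the preimage of $W$;
- they have flux zero at all discs, and extend over those whose decomposition group is not pro-$p$.

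We claim that *on a short enough node, a full $\bar\rho$ has a full lift with flux $\Phi$*. Here short means that $ss'$ divides a prescribed $t_m$.

Let $L_0$ be the tame cover, $\Theta$ its group, $\kappa'$ its constant field, and $u$ a coordinate on it which is a root of a constant times $s$. The space
$$\mathcal V=\bigoplus_{0<j<J,\ p\nmid j}\kappa'u^j$$
contains arbitrarily many copies of the regular representation of $\Theta$ as $J$ grows. So the trace on $\mathcal V\otimes Z(-1)$ has image of large dimension.

Let $c=t_n^p$ for a large fixed $n$. Suppose $\sum \bar g_i\otimes z_i$ has nonzero trace. By (2.1), the corestriction of $\sum(1+cg_i)\otimes z_i$ pairs nontrivially with some $1+\lambda^pc^{-1}fu^{-j}$, where $j<J$ and $f$ lifts a constant. On a short node these elements are units. So the rank $r$ of the map $H^1(\pi_x,Z)\to\mathrm{Hom}(A_{L_0}^*,Z)$ is as large as we like.

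Since $\Phi$ lifts the flux of $\bar\rho$, some lift $\rho_0$ exists. Twist it by a random element $z$ of a large finite subspace of $H^1(\pi_x,Z)$. Let $\alpha\in H^2(\mathcal G,\mu)$ be a class which is not inflated, and consider $\mathrm{inv}((z\rho_0)^*\alpha)$ as a function of $z$.

- If $\alpha_Z=0$, it is affine by (8.1), and it is not constant. Indeed, over the field $L$ of (8), a nonzero character either pairs with a unit, by fullness, or is constant and pairs with $s$.
- If $\alpha_Z\ne0$, then $\alpha_Z:Z\to Z^*$ is an isomorphism. The function is quadratic, with polar form of rank at least $r$.

The corresponding exponential averages are thus zero, or at most $p^{-r/2}$ in absolute value. So the flux equals $\Phi$ with probability at least $|h(\mathcal G)|^{-1}-p^{-r/2}$. Fullness fails with probability at most $|H^1(\mathcal P,\mathbf F_p)|\,p^{-r}$. For large $r$ this proves the claim.

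Now subdivide so that the given homomorphisms extend fully over the two outer nodes, by (9.b), and so that all other nodes are short. On each component apply Lemma 5. The fixed points are the two nodes and the discs whose group is not pro-$p$. A free point of index prime to $p$ exists by Chebotarev's theorem, since $\Gamma'/W$ has cyclic Sylow $p$-subgroups.

On each node we multiply the two resulting twists. Each is trivial at the opposite end, so compatibility, flux and fullness are preserved. After the last stage, Proposition 1 fills the remaining discs. ∎

### (10) End of the proof

We place components in the initial node, using Proposition 2 in four ways. By Proposition 3, it suffices that the two ends of every node be full for the same group and have opposite fluxes.

Let $\phi_i\in h(G\times\Gamma)$ be the functional $\alpha\mapsto\mathrm{inv}_k\,\alpha(\mathcal E_i)$. On the branches of $C_-$ and $C_+$, the constant torsors are full for the graphs of $\rho_1$ and $\rho_2$. Their fluxes are $\phi_1$ and $-\phi_2$.

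**(10.a) Enlarging the group.** Let $\mathcal G'\subset\mathcal G$ be groups as in (9), with the same projection $\Gamma'$. Suppose that $P=\mathcal G'\cap G$ is normal in $\mathcal G$, and that $Z=(\mathcal G\cap G)/P$ is a chief factor. Then $\mathcal G/P=Z\rtimes\Gamma'$.

On a component with two nodes, choose a class in $H^1(F,Z)$ which is trivial at the first node, wildly ramified at the second, and unramified elsewhere. For instance, corestrict from the tame cover an Artin–Schreier class whose polar part has nonzero trace, as in the proof of Proposition 3. This class defines $\delta$.

Proposition 2 gives a component whose two ends are full for $\mathcal G'$ and for $\mathcal G$. It transmits the flux through $h(\mathcal G')\to h(\mathcal G)$.

**(10.b) Removing the tame part.** Let $G_1=\rho_1(\Gamma)$ and $P=\rho_1(W)$. By (10.a), we may pass from the graph of $\rho_1$ to its product with $P$. The group $T=G_1/P$ is generated by a tame inertia element $\tau$ and a Frobenius $\sigma$. Write $\sigma=\sigma'\sigma_p$, with $\sigma_p$ its $p$-part. Then $T=N\rtimes\langle\sigma_p\rangle$, where $N=\langle\tau,\sigma'\rangle$ has order prime to $p$.

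Take a component with nodes $0$ and $\infty$. There is a homomorphism $\Gamma_F\to T$ with three properties: it is constant modulo $N$, it is given by $\rho_1$ at $0$, and it has image $\langle\sigma_p\rangle$ at $\infty$.

To construct it, use the Grunwald–Wang theorem for $F$ to find a character to $\langle\sigma'\rangle$ which is trivial at $\infty$ and unramified with Frobenius $\sigma'$ at $0$. Multiply it by the constant character with Frobenius $\sigma_p$. It remains to find a class with values in the twisted module $\langle\tau\rangle$. This module becomes isomorphic to a group of roots of unity over a finite extension in which $0$ splits completely. A corestricted Kummer class therefore takes the required values at $0$ and $\infty$.

Together with the natural map to $\Gamma$, this homomorphism defines $\delta$. Let $\mathcal G\subset G_1\times\Gamma$ be the preimage of its image. Mark the discs where $\delta$ ramifies. Inertia there has order prime to $p$, so at the inner end $\delta$ factors through a group with $\mathrm{cd}_p=1$. It therefore has a lift of flux zero.

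The decomposition groups of $\delta$ at both nodes are isomorphic to $\Gamma$. The group $\mathcal G_\infty$ has index prime to $p$, so $h(\mathcal G_\infty)\to h(\mathcal G)$ is onto. By Proposition 2, we may pass to $\mathcal G_\infty$ without changing the image of the flux in $h(G\times\Gamma)$.

The projection of $\mathcal G_\infty$ to $G$ is a $p$-group. After conjugation it lies in a fixed Sylow $p$-subgroup $S$. Multiplying by the terms of a chief series of $S$ and using (10.a), we reach $S\times\Gamma$.

Do the same from the side of $\rho_2$. We obtain elements $\Phi_1,\Phi_2\in h(S\times\Gamma)$ with images $\phi_1,\phi_2$.

**(10.c) Using the hypothesis.** The difference $\Phi_1-\Phi_2$ is a finite sum of elements of two kinds:

- residues $\langle-;g,w\rangle$, with $g\in S$ and $w$ a pro-$p$ element of $S\times\Gamma$;
- images of elements $y-cy$, where $Q\subset S$, $y\in h(Q\times\Gamma)$, and $c\in N_G(Q)$ has order prime to $p$.

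To see this, let $\alpha\in H^2(S\times\Gamma,\mu)$ be killed by all these elements. By Alperin's theorem [1], fusion in $S$ is generated by the groups $N_G(Q)$ in which $N_S(Q)$ is a Sylow subgroup. Such a group is generated by $N_S(Q)$ and elements of order prime to $p$. So $\alpha$ is stable, and comes from $G\times\Gamma$.

A residue depends only on the $p$-part of $w$. Together with $g$, this $p$-part generates a group whose image in $G$ can be conjugated into $S$. So all residues of $\alpha$ on $G\times\Gamma$ vanish. By (iv), $\Phi_1(\alpha)=\Phi_2(\alpha)$. The assertion follows by duality of finite groups.

**(10.d) The middle component.** Put a component $C$ between the two chains. On it take $\mathcal G=S\times\Gamma$ and $P=S$, with $\delta$ the natural map.

For each term $\langle-;g,w\rangle$, Lemma 4 gives a prime whose Frobenius in $\Gamma$ is, up to conjugation, close to the component of $w^j$, for some $j$ prime to $p$. Mark this prime. At the inner end, send the Frobenius to $w^j$ in the factor $S$, and a generator of inertia to $g^{\pm1/j}$. The flux is then the given residue, with either sign.

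For each term $y-cy$, choose a disc of $C$ of degree prime to $p$. Its decomposition group $\Gamma'\subset\Gamma$ contains $W$ and has index prime to $p$. So $y$ lifts to $h(Q\times\Gamma')$. By (9.b), a blow-up at a high level gives a node on which the natural map is full. Instead, blow up the disc at a still higher level. The new component $C'$ then has a single node, which is full, and its inertia maps onto $W$ by (9.a).

On $C'$ take $\mathcal G=Q\langle c\rangle\times\Gamma'$ and $P=Q$. Let $\delta$ be given by a character onto $\langle c\rangle$ which is trivial at the node and totally ramified at some disc. Mark its ramification points as in (10.b). The element $y-cy$ vanishes in $h(\mathcal G)$ and in $h(\Gamma')$. So Proposition 2 realizes it, with either sign, as the flux at the node. By (10.a), we enlarge $Q\times\Gamma'$ to $S\times\Gamma'$ between $C'$ and $C$.

By (10.c), the signs may be chosen so that the fluxes prescribed on $C$ add up to zero. Apply Proposition 2 to $C$, and Proposition 3 to every node. This fills the initial node. By (4) and (1), Theorem 1 is proved. ∎

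## 2. Corollaries

*Proof of Theorem 2.* Suppose $\mu_p\not\subset k$, and let $\alpha\in H^2(G\times\Gamma_k,\mu)$ have no nonzero residue. The group $H^2(G,\mu)=\mathrm{Hom}(H_2(G,\mathbf Z),\mu)$ has no nonzero $\Gamma_k$-invariants. So $\alpha$ is the sum of a constant class and a class $\beta\in H^1(k,\mathrm{Hom}(G,\mu))$.

Take $w=(1,\gamma)$ with $\gamma\in\Gamma_{k(\mu)}$, and let $g$ vary. The vanishing of the residues shows that $\beta$ dies over $k(\mu)$. The abelian group $\mathrm{Gal}(k(\mu)/k)$ contains an element acting on $\mathrm{Hom}(G,\mu)$ without nonzero fixed points, so $\beta=0$. Thus condition (iv) always holds.

The case $\mu_p\subset k$ is the proposition in the appendix. ∎

*Remarks and corollaries*

(1) Evaluation embeds the set of $R$-equivalence classes of $G$-torsors into the dual of the $p$-primary part of the finite group $\mathrm{Br}(X)/\mathrm{Br}(k)$. In other words, *on $(\mathrm{GL}_n/G)(k)$, $R$-equivalence coincides with Brauer equivalence*.

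(2) *Let $K$ be an algebraic extension of $\mathbf Q_p$ whose degree is divisible by $p^\infty$. Then any finitely many $G$-torsors over $K$ are fibres of one geometrically connected $G$-cover of the line.* This applies, for instance, to the maximal unramified extension and to $\mathbf Q_p(\mu_{p^\infty})$.

Indeed, let $k'$ run through the finite subextensions. There are exact sequences
$$0\to H^1(k',\mathrm{Pic}\,\overline X)\to\mathrm{Br}(X_{k'})/\mathrm{Br}(k')\to\mathrm{Br}(\overline X),$$
in which $\mathrm{Pic}\,\overline X$ is a lattice and $\mathrm{Br}(\overline X)$ is finite. So the restriction maps between the middle terms are surjective from some field $k_0$ on. We may assume that the torsors are defined over $k_0$. The finitely many $p$-primary differences $\alpha(\mathcal E_i)-\alpha(\mathcal E_j)\in\mathrm{Br}(k_0)$ die in some $k'$. Apply Theorem 1 over $k'$.

## Appendix

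We show that the obstruction in Theorem 1 occurs over every $p$-adic field containing $\mu_p$. Related Brauer classes give the counterexamples to the Grunwald problem in [5]. For nonconstant group schemes, examples with odd $p$ appear in [14].

**Proposition.** *If $\mu_p\subset k$, there are a $p$-group $G$ and a $G$-torsor over $k$ which is not $R$-equivalent to the trivial torsor.*

*Proof.* The maximal pro-$p$ quotient $\Pi$ of $\Gamma_k$ is a Demushkin group of rank at least $3$. Its open subgroups have rank at least $3$, and its closed subgroups of infinite index are free [20]. Hence a nonzero class $\alpha\in H^2(\Pi,\mu_p)=\mathrm{Br}(k)[p]$ vanishes on every closed subgroup generated by two elements. So its pull-back to $\Pi\times\Gamma_k$ has no nonzero residue.

The class $\alpha$ comes from some finite quotient of $\Pi$. For each larger finite quotient $G$, the pairs $(g,w)$ with nonzero residue form a compact set. The inverse limit of these sets is empty, so one of them is empty.

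For that group $G$, the class $\alpha$ has no nonzero residue. It vanishes on the trivial torsor, and it does not vanish on the torsor given by $\Gamma_k\to G$. By step (1) of Section 1, these two torsors are not $R$-equivalent. ∎
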